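\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}[theorem]{Set-up}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sY}{{\mathcal Y}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title[Bianchi groups and rational curves on K3 surfaces]{Bianchi groups in $\PSL_2(\R)$ and $\SO(3)$ via rational curves on K3 surfaces}
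\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the level two congruence subgroup of every Bianchi group embeds in every non-solvable connected Lie group. In particular, every non-compact arithmetic hyperbolic $3$-manifold has a finite cover whose fundamental group acts faithfully on the circle by projective transformations and on the $2$-sphere by rotations. The embeddings come from actions on a smooth rational curve in a real K3 surface.
\end{abstract}

\maketitle

\section{Introduction}

All surfaces in this note are complex. An embedding of groups means an injective homomorphism, whose image need not be discrete. The results are Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}.

A surface group embeds both in $\PSL_2(\R)$ and in $\SO(3)$ (see \cite{BGSS06} for much more general statements). We are interested in the corresponding problem in dimension three.

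\begin{question}\label{ques1}
Let $W$ be a hyperbolic $3$-manifold of finite volume. Does some finite index subgroup of $\pi_1(W)$ embed in $\PSL_2(\R)$, or at least in the group of real analytic diffeomorphisms of the circle? Does some finite index subgroup embed in $\SO(3)$?
\end{question}

When the trace field of $W$ has a real place, a Galois conjugate of the holonomy gives a faithful representation in one of the two real forms of $\PSL_2(\C)$ (see \cite{MR03}, \cite{Ca06}, \cite{CD18}). This method never applies to a non-compact arithmetic manifold. Its fundamental group is, up to conjugation, commensurable with a {\it Bianchi group} $\PSL_2(\sO_d)$, where $\sO_d$ is the ring of integers of an imaginary quadratic field $\Q(\sqrt{-d})$ (\cite[Theorem 8.2.3]{MR03}). So the trace field of every finite cover contains $\sqrt{-d}$.

We settle Question \ref{ques1} for all these manifolds. Put
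$$\Gamma_d := \{\gamma \in \SL_2(\sO_d)\, |\, \gamma \equiv 1 \bmod 2\}/\{\pm 1\}\,\, .$$

\begin{theorem}\label{thm1}
For every $d$, the group $\Gamma_d$ embeds in $\PSL_2(\R)$ and in $\SO(3)$. More precisely, $\Gamma_d$ embeds in a connected Lie group $G$ if and only if $G$ is not solvable. In particular, both parts of Question \ref{ques1} are affirmative for every non-compact arithmetic hyperbolic $3$-manifold.
\end{theorem}

The actions on the circle can be made as small as we like:

\begin{theorem}\label{thm2}
For every $d$, there is a sequence of embeddings $\Gamma_d \to \PSL_2(\R)$ converging pointwise to the trivial homomorphism.
\end{theorem}

All our embeddings are deformations of the discrete one, in the following sense:

\begin{theorem}\label{thm3}
For every $d$, there is an absolutely irreducible closed subvariety $\sY \subset \Hom(\Gamma_d, \PGL_2)$, defined over $\Q$, such that:
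\begin{enumerate}
\item $\sY(\C)$ contains the inclusion $\Gamma_d \subset \PGL_2(\C)$, its complex conjugate, the trivial homomorphism, and embeddings in $\PSL_2(\R)$ and in $\PSU(2) \simeq \SO(3)$;
\item for all but finitely many primes $p$, the set $\sY(\Q_p)$ contains an embedding $\Gamma_d \to \PGL_2(\Z_p)$.
\end{enumerate}
\end{theorem}

Let us compare these statements with earlier work. The holonomy of a cusped manifold can always be deformed, by Thurston's theorem. The difficulty is to find enough real points in its component of the character variety, and this component need not even be defined over $\R$ (Long--Reid \cite{LR11}). For a few small $d$, one can pass to a link complement and compute. For instance, the figure eight knot group has finite index in $\PSL_2(\sO_3)$, and its real representations are described in \cite{Bu90}, \cite{Kh03}. We know of no earlier result of this kind for general $d$.

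Another approach is through right-angled Coxeter and Artin groups, in which Bianchi groups virtually embed (\cite{ALR01}). It gives faithful $C^{\infty}$ actions on the line (Baik--Kim--Koberda \cite{BKK16}) and, as Agol observed, embeddings in compact Lie groups of larger dimension. It does not give Theorem \ref{thm1}: already the right-angled Artin group of the path with four vertices has no faithful $C^2$ action on the circle (\cite{BKK19}).

Our proof is algebro-geometric. The group $\Gamma_d$ acts on the Kummer surface of $E \times E$, where $E = \C/\sO_d$. On the exceptional curve $C \simeq \P^1$ over the origin, this is the usual action by M\"obius transformations. The surface deforms together with the curve and the group action, over a connected period domain of dimension $15$. Real points are easy to find there by lattice theory. We also find a member on which $C$ meets three other invariant curves, so that the action on $C$ is trivial.

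Deforming automorphisms of a K3 surface by means of the Torelli theorem is a familiar technique (see e.g.\ McMullen \cite{Mc02}). The use of three invariant curves to force a large group to fix a rational curve pointwise is taken from Oguiso \cite[Proposition 3.4]{Og17}. Whether the automorphism group of a surface acts faithfully on an invariant rational curve is a question going back to Coble \cite{Co39} (see \cite{OY20}, \cite{Pi26}).

We do not answer Question \ref{ques1} for closed or non-arithmetic manifolds, and we do not settle Coble's question. See Remark \ref{rem51}.

After recalling standard facts in Section \ref{sect2}, we construct the family of representations in Section \ref{sect3}. Theorem \ref{thm2} is proved in Section \ref{sect4}, and Theorems \ref{thm1} and \ref{thm3} in Section \ref{sect5}.

\section{Some standard facts on lattices and K3 surfaces}\label{sect2}

We write $(x,y)$ for the bilinear form of a lattice $L$, and $x^2 := (x,x)$. The lattice $L(2)$ is $L$ with the form multiplied by $2$, and $L^*$ is the dual lattice. A {\it root} is an element of square $-2$. We denote by $U$ the even unimodular lattice of signature $(1,1)$, and by $D_4$ and $E_8$ the negative definite root lattices. The K3 lattice is $\Lambda := U^{\oplus 3} \oplus E_8^{\oplus 2}$.

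We need the following special cases of \cite[Theorems 1.12.4, 1.14.4]{Ni80}.

\begin{theorem}\label{thm21}
\begin{enumerate}
\item An even negative definite lattice of rank $2$ has a primitive embedding in $E_8$. An even lattice of signature $(1,7)$ has a primitive embedding in $U^{\oplus 2} \oplus E_8^{\oplus 2}$.
\item If $j$ and $j'$ are primitive embeddings in $\Lambda$ of an even lattice of signature $(1,4)$, then $j' = g \circ j$ for some $g \in {\rm O}(\Lambda)$.
\end{enumerate}
\end{theorem}

A {\it marked} K3 surface is a K3 surface $X$ with an identification $H^2(X,\Z) = \Lambda$. Its {\it period} is the point $H^{2,0}(X) \in \P(\Lambda_{\C})$. We use the same letter for such a point and for a vector representing it. The following facts can be found in \cite[Chapter VIII]{BHPV04} and \cite[Chapters 6--8]{Hu16}.

\begin{theorem}\label{thm22}
\begin{enumerate}
\item Every $\omega \in \P(\Lambda_{\C})$ with $\omega^2 = 0$ and $(\omega, \overline{\omega}) > 0$ is the period of a marked K3 surface $X$, and $\NS(X) = \Lambda \cap \omega^{\perp}$.
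\item For each root $\delta \in \NS(X)$, exactly one of $\pm\delta$ is effective. The K\"ahler cone consists of the elements of the positive cone of $H^{1,1}(X,\R)$ that are positive on all effective roots. The hyperplanes $\delta^{\perp}$ are locally finite in the positive cone, and the Weyl group acts transitively on the resulting chambers.
\item A Hodge isometry between the second cohomology lattices of two K3 surfaces which sends some K\"ahler class to a K\"ahler class is induced by a unique isomorphism.
\item The Kuranishi family of a K3 surface is universal, and its period map is a local isomorphism.
\end{enumerate}
\end{theorem}

We also use one case of the classification of real K3 surfaces (\cite[Theorem 3.10.6]{Ni80}).

\begin{theorem}\label{thm23}
Let $\sigma$ be an anti-holomorphic involution of a projective K3 surface $X$. If the invariant lattice of $\sigma^*$ in $H^2(X,\Z)$ is isomorphic to $U(2) \oplus E_8(2)$, then $\sigma$ has no fixed point.
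\end{theorem}

Finally, the anti-holomorphic involutions of $\P^1$ form two conjugacy classes under $\PGL_2(\C)$, each of which is open in the space of all such involutions. They are represented by $z \mapsto \overline{z}$, which has fixed points, and by $z \mapsto -1/\overline{z}$, which has none. The centralizers are $\PGL_2(\R)$ and $\PSU(2)$ respectively.

\section{Representations arising from deformations of a Kummer surface}\label{sect3}

The goal of this section is Proposition \ref{prop34}. We fix $d$ and write $\Gamma := \Gamma_d$. Being arithmetic, $\Gamma$ is finitely presented.

\begin{setup}\label{st31}
Let $E = \C/\sO_d$ and $A = E \times E$. Let $X_0$ be the minimal resolution of $A/\{\pm 1\}$, and $C_0$ the exceptional curve over the origin. We fix a marking of $X_0$, and denote by $\omega_0$ the period and by $c \in \Lambda$ the class of $C_0$.

The orthogonal complement of the $16$ exceptional curves is naturally $H^2(A,\Z)(2)$, and the half sum $e$ of their classes lies in $\Lambda$ (\cite[Chapter VIII]{BHPV04}). We put
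$$M := \NS(A)(2) \subset \Lambda\,\, ,\,\,\,\, N := M \oplus \Z c\,\, ,\,\,\,\, T := N^{\perp}\,\, .$$
We denote by $\sP \subset M_{\R}$ the ample cone of $A$. It is one of the two components of $\{x \in M_{\R}\, |\, x^2 > 0\}$.
\end{setup}

As $E$ has complex multiplication, $A$ has Picard number $4$. The two factors of $A$ span a copy of $U$. Hence
\begin{equation}\label{eq31}
M \simeq (U \oplus P)(2)
\end{equation}
for an even negative definite lattice $P$ of rank $2$. In particular, $m^2 \in 4\Z$ for all $m \in M$. The signatures of $N$ and $T$ are $(1,4)$ and $(2,15)$.

The sublattice $N$ is primitive. Indeed, let $m + kc \in \Lambda$ with $m \in M_{\Q}$ and $k \in \Q$. Then $k = -(m + kc, e) \in \Z$, and so $m \in M_{\Q} \cap \Lambda = M$.

The linear action of $\SL_2(\sO_d)$ on $A$ induces an action of $\Gamma$ on $X_0$, and hence on $\Lambda$. This action preserves $M$ and $\sP$. It fixes each of the $16$ exceptional classes, by the congruence condition. It fixes the holomorphic $2$-form and its conjugate, because the determinant is $1$. These $18$ classes span $M^{\perp}_{\C}$. Therefore
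\begin{equation}\label{eq32}
\Gamma \text{ acts trivially on } M^{\perp}\,\, .
\end{equation}
The action of $\Gamma$ on $C_0 = \P(\C^2)$ is the inclusion $\Gamma \subset \PGL_2(\C)$.

The set $\{\omega \in \P(T_{\C})\, |\, \omega^2 = 0,\, (\omega,\overline{\omega}) > 0\}$ has two connected components, which are interchanged by complex conjugation. Let $D$ be the one containing $\omega_0$. It is a complex manifold of dimension $15$. For $\delta \in \Lambda$, let $\delta_M \in M^*$ and $\delta_T \in T^*$ be its orthogonal projections. For $\omega \in D$, let $R_{\omega}$ be the set of roots of $\Lambda$ orthogonal to both $M$ and $\omega$. These roots lie in a negative definite lattice, so $R_{\omega}$ is a finite root system. It contains $c$. We set
\begin{align*}
D' &:= \{\omega \in D\, |\, \delta_M^2 \ge 0 \text{ for every root } \delta \in \Lambda \cap \omega^{\perp}\}\,\, ,\\
D'' &:= \{\omega \in D'\, |\, R_{\omega} = \{\pm c\}\}\,\, .
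\end{align*}

\begin{proposition}\label{prop31}
The complements of $D'$ and $D''$ in $D$ are locally finite unions of hypersurfaces. In particular, $D'$ and $D''$ are open, dense and connected. Moreover, $\omega_0 \in D'$.
\end{proposition}

\begin{proof}
These complements are unions of sets $D \cap \delta_T^{\perp}$, where $\delta$ is a root such that either $\delta_M^2 < 0$, or $\delta_M = 0$ and $\delta \ne \pm c$. In both cases $\delta_T^2 \ge -2$.

We claim that $\delta_T \ne 0$. Otherwise $\delta = m + kc \in N$, with $m^2 = 2k^2 - 2$. As $m^2 \in 4\Z$, we have $k \neq 0$. So $m^2 \ge 0$, and $m = 0$ only if $\delta = \pm c$. This excludes both cases.

The orthogonal complement of a positive definite plane in $T_{\R}$ is negative definite. Hence $D \cap \delta_T^{\perp}$ is empty unless $\delta_T^2 < 0$, and then it is a hypersurface. For the same reason, the vectors $v \in T_{\R}$ with $v^2 \ge -2$ which are orthogonal to some point of a given compact subset of $D$ form a bounded set. Only finitely many of them are in $T^*$. This proves local finiteness.

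Suppose that a root $\delta \in \NS(X_0)$ satisfies $\delta_M^2 < 0$. Then $(\delta, h) = 0$ for some $h \in \sP \cap M$. The class $h$ is the pullback of an ample $\Q$-divisor on $A/\{\pm 1\}$, and one of $\pm\delta$ is effective. So $\delta$ is a combination of the exceptional curves. Then $\delta_M = 0$, a contradiction. Thus $\omega_0 \in D'$.
\end{proof}

Let $\omega \in D'$, and let $\delta \in \Lambda \cap \omega^{\perp}$ be a root which is not in $R_{\omega}$. Then $\delta_M \ne 0$ and $\delta_M^2 \ge 0$. As $M$ has signature $(1,3)$, it follows that
\begin{equation}\label{eq33}
(\delta, h) \text{ is non-zero for } h \in \sP, \text{ and its sign is independent of } h\,\, .
\end{equation}

We call a marked K3 surface $X$ {\it adapted} if its period is in $D'$, the cone $\sP$ lies in the closure of the K\"ahler cone, and $c$ is the class of a smooth rational curve $C \subset X$. The surface $X_0$ is adapted. An adapted surface is projective, as $\NS(X)$ contains a class of positive square.

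\begin{proposition}\label{prop32}
Let $\omega \in D'$.
\begin{enumerate}
\item Let $B$ be a set of simple roots of $R_{\omega}$ containing $c$. Then there is an adapted surface of period $\omega$ on which every element of $B$ is the class of a smooth rational curve. This surface has a K\"ahler class in the real span of $M$ and $B$.
\item On any adapted surface $X$ of period $\omega$, the action of $\Gamma$ on $\Lambda$ is induced by a unique action on $X$. This action preserves every smooth rational curve whose class is in $R_{\omega}$.
\item If $\omega \in D''$, then the adapted surface of period $\omega$ is unique up to an isomorphism of marked surfaces, and this isomorphism is $\Gamma$-equivariant.
\end{enumerate}
\end{proposition}

\begin{proof}
We show (1). Choose $h \in \sP$, and choose $b$ in the real span of $B$ with $(b,\beta) > 0$ for all $\beta \in B$. By (\ref{eq33}), the roots of $\Lambda \cap \omega^{\perp}$ orthogonal to $h$ are exactly those of $R_{\omega}$. So the classes $h + \epsilon b$ lie in a single chamber for all small $\epsilon > 0$. Take a marked K3 surface $X$ of period $\omega$. After changing the marking by a sign and an element of the Weyl group, this chamber is the K\"ahler cone.

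Now $h$ is non-negative on all effective roots. By (\ref{eq33}), so is every element of $\sP$. Hence $\sP$ lies in the closure of the K\"ahler cone.

Each $\beta \in B$ is effective, and $(\beta, h) = 0$. So every irreducible component of an effective divisor of class $\beta$ is orthogonal to $h$. By the Hodge index theorem and adjunction, it is a smooth rational curve. Its class is in $R_{\omega}$ by (\ref{eq33}), and is positive on $b$. As a simple root is not a sum of two or more positive roots, $\beta$ is the class of a smooth rational curve.

Next, let $X$ be any adapted surface of period $\omega$. By (\ref{eq33}), a root of $\NS(X)$ outside $R_{\omega}$ is effective if and only if it is positive on $\sP$. The group $\Gamma$ preserves $\sP$, and it fixes $\omega$ and every element of $R_{\omega}$ by (\ref{eq32}). So it acts by Hodge isometries which preserve the positive cone and the set of effective roots. The assertion (2) follows from Theorem \ref{thm22} (2), (3), since a smooth rational curve on a K3 surface is determined by its class.

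If $R_{\omega} = \{\pm c\}$, the same description determines all effective roots, and hence the K\"ahler cone. So (3) also follows from Theorem \ref{thm22} (3).
\end{proof}

For $\omega \in D''$, we denote by
$$\rho_{\omega} : \Gamma \to \Aut(C) \simeq \PGL_2(\C)$$
the action on the curve $C$ of the adapted surface of period $\omega$. It is well defined up to conjugation.

\begin{proposition}\label{prop33}
Let $X$ be an adapted surface of period $\eta \in D'$. Then there are a connected open neighborhood $V \subset D'$ of $\eta$ and homomorphisms $r_{\omega} : \Gamma \to \PGL_2(\C)$, depending holomorphically on $\omega \in V$, such that $r_{\eta}$ is the action on $C \subset X$, and $r_{\omega}$ is conjugate to $\rho_{\omega}$ for all $\omega \in V \cap D''$.
\end{proposition}

\begin{proof}
We identify the base of the Kuranishi family of $X$ with its image under the period map. Let $\{X_{\omega}\}_{\omega \in V}$ be the restriction of this family to a small ball $V \subset D'$ around $\eta$. We shrink $V$ finitely many times below.

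By universality, each element of a finite generating set of $\Gamma$ extends to an automorphism of the germ of the Kuranishi family. The induced map on the base is given by the action on $\Lambda$, so it is the identity on $V$ by (\ref{eq32}). We obtain automorphisms of $X_{\omega}$ depending holomorphically on $\omega \in V$. They satisfy the relations of $\Gamma$, because an automorphism of a K3 surface is determined by its action on cohomology.

The class $c$ is of type $(1,1)$ on every $X_{\omega}$, so $\sO_X(C)$ extends to a line bundle on the family. We have $h^0(\sO_X(C)) = 1$ and $h^i(\sO_X(C)) = 0$ for $i > 0$. Hence the section defining $C$ extends as well. Its zero locus is a family of smooth rational curves $C_{\omega} \subset X_{\omega}$ of class $c$, which we identify with $\P^1 \times V$. The action of $\Gamma$ on $C_{\omega}$ defines $r_{\omega}$.

It remains to see that $X_{\omega}$ is adapted for $\omega$ close to $\eta$. Fix $h \in \sP$, and choose K\"ahler classes $\kappa_{\omega}$ on $X_{\omega}$ depending continuously on $\omega$. We have $(h, \kappa_{\omega}) > 0$ near $\eta$, so $h$ is in the positive cone of $X_{\omega}$. By (\ref{eq33}), it suffices to show that $h$ is non-negative on the effective roots of $X_{\omega}$.

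Suppose not. Then there are $\omega_n \to \eta$ and roots $\delta_n \in \Lambda \cap \omega_n^{\perp}$ with
$$(\delta_n, \kappa_{\omega_n}) > 0 > (\delta_n, h)\,\, .$$
For some $t_n \in [0,1]$, the root $\delta_n$ is orthogonal to the positive definite $3$-space spanned by ${\rm Re}\, \omega_n$, ${\rm Im}\, \omega_n$ and $t_n \kappa_{\omega_n} + (1-t_n)h$. These spaces stay in a compact set of positive definite $3$-spaces, and $\Lambda$ has signature $(3,19)$. So the $\delta_n$ are bounded, and we may assume that they are all equal to one root $\delta$. In the limit we get $\delta \in \NS(X)$ and $(\delta, \kappa_{\eta}) \ge 0$. Thus $\delta$ is effective on $X$, while $(\delta, h) < 0$. This is impossible, as $X$ is adapted.
\end{proof}

\begin{proposition}\label{prop34}
There is a countable union $Z$ of proper closed analytic subsets of $D''$ such that $\rho_{\omega}$ is injective for all $\omega \in D'' \setminus Z$.
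\end{proposition}

\begin{proof}
For $g \in \PGL_2(\C)$, put $\theta(g) := \tr(\tilde{g})^2/\det(\tilde{g})$, where $\tilde{g}$ is any matrix representing $g$. This is a holomorphic class function, and $\theta(g) = 4$ exactly when $g$ is trivial or parabolic. By Proposition \ref{prop33}, the function $\omega \mapsto \theta(\rho_{\omega}(\gamma))$ is holomorphic on $D''$ for each $\gamma \in \Gamma$. By the same proposition applied to $X_0$, it tends to $\theta(\gamma)$ as $\omega \to \omega_0$. As $D''$ is connected,
$$Z_{\gamma} := \{\omega \in D''\, |\, \theta(\rho_{\omega}(\gamma)) = 4\}$$
is a proper closed analytic subset whenever $\theta(\gamma) \ne 4$. Let $Z$ be the union of these subsets.

Let $\omega \in D'' \setminus Z$. Then every element $\gamma$ of ${\rm Ker}\, \rho_{\omega}$ satisfies $\theta(\gamma) = 4$. Suppose that the kernel contains some $u \ne 1$. Then $u$ is parabolic. As $\Gamma$ fixes no point of $\P^1$, the kernel also contains a conjugate $u'$ of $u$ with a different fixed point. In suitable coordinates,
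$$u = \begin{pmatrix} 1 & a \\ 0 & 1 \end{pmatrix}\,\, ,\,\,\,\, u' = \begin{pmatrix} 1 & 0 \\ a' & 1 \end{pmatrix}\,\, ,\,\,\,\, aa' \ne 0\,\, .$$
Then $\theta(u^n u') = (2 + naa')^2 \ne 4$ for large $n$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sect4}

We keep the notation of Section \ref{sect3}. We call an involution $s \in {\rm O}(\Lambda)$ {\it admissible} if $s = -1$ on $N$ and the invariant lattice $\Lambda^s$ has exactly one positive direction.

Let $s$ be admissible. Then $\Lambda^s \subset T$, and each eigenspace of $s$ in $T_{\R}$ has one positive direction. So there are $x, y \in T_{\R}$ with
$$s(x) = x\,\, ,\,\,\,\, s(y) = -y\,\, ,\,\,\,\, x^2 = y^2 > 0\,\, .$$
One of the points $x \pm \sqrt{-1}\,y$ is in $D$, and it is fixed by $\omega \mapsto s(\overline{\omega})$. Hence this map is an anti-holomorphic involution of $D$. Its fixed locus $D^s$ is a non-empty totally real submanifold of real dimension $15$.

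\begin{proposition}\label{prop41}
Let $s$ be an admissible involution.
\begin{enumerate}
\item The set $D^s \cap (D'' \setminus Z)$ is dense in $D^s$.
\item Let $\omega \in D^s \cap D'$, and let $B$ and $X$ be as in Proposition \ref{prop32} (1). Assume that $s = -1$ on $B$, which is automatic if $\omega \in D''$. Then $s$ is induced by an anti-holomorphic involution $\sigma$ of $X$. This involution commutes with $\Gamma$ and preserves each curve whose class is in $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
A holomorphic function on a connected open subset of $D$ which vanishes on a non-empty open subset of $D^s$ is zero. So $D \setminus D''$ and each of the analytic sets forming $Z$ meet $D^s$ in nowhere dense subsets. Baire's theorem gives (1).

We show (2). The complex conjugate surface $\overline{X}$ has period $\overline{\omega}$, and its K\"ahler cone is the negative of that of $X$. The isometry $s$ interchanges the two periods. By Proposition \ref{prop32} (1), there is a K\"ahler class $\kappa$ of $X$ with $s(\kappa) = -\kappa$. So Theorem \ref{thm22} (3) gives an anti-holomorphic automorphism $\sigma$ of $X$ with $\sigma^* = s$.

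As $s = -1$ on $M$, it commutes with $\Gamma$ on $\Lambda$ by (\ref{eq32}). Thus $\sigma^2$ and the commutators of $\sigma$ with the elements of $\Gamma$ are holomorphic automorphisms acting trivially on cohomology, and so they are trivial. Finally, $\sigma$ reverses the orientation of complex curves. Hence it sends the curve of class $\beta \in B$ to a curve of class $-s(\beta) = \beta$, that is, to itself.
\end{proof}

\begin{proposition}\label{prop42}
There are an admissible involution $s_1$ with $\Lambda^{s_1} \simeq U$, an adapted surface $X_1$ of period $\omega_1 \in D^{s_1}$, and an anti-holomorphic involution $\sigma_1$ of $X_1$ inducing $s_1$, such that $\Gamma$ acts trivially on $C \subset X_1$ and $\sigma_1$ has a fixed point on $C$.
\end{proposition}

\begin{proof}
Let $N_1 := M \oplus D_4$. We regard $N$ as a primitive sublattice of $N_1$, by identifying $c$ with the central simple root of $D_4$. The other simple roots $c_1$, $c_2$, $c_3$ satisfy $(c, c_i) = 1$, and $(c_i, c_j) = 0$ for $i \ne j$.

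Write $\Lambda = U \oplus (U^{\oplus 2} \oplus E_8^{\oplus 2})$, and embed $N_1$ primitively in the second summand by Theorem \ref{thm21} (1). By Theorem \ref{thm21} (2), we may move the decomposition and the embedding by an isometry of $\Lambda$ so that the embedding extends the given inclusion $N \subset \Lambda$. Let $s_1$ be $1$ on the first summand $U$ and $-1$ on the second. It is admissible.

The lattice $K := (U \oplus N_1)^{\perp}$ has signature $(1,11)$. Choose $x \in U_{\R}$ and $y \in K_{\R}$ with $x^2 = y^2 > 0$, such that $x$ is orthogonal to no non-zero element of $U_{\Q}$, and $y$ to no non-zero element of $K_{\Q}$. Changing the sign of $y$ if necessary, we have
$$\omega_1 := x + \sqrt{-1}\,y \in D^{s_1}\,\, ,\,\,\,\, \Lambda \cap \omega_1^{\perp} = N_1\,\, .$$
If $m + v$ is a root of $N_1$, with $m \in M$ and $v \in D_4$, then $m^2 = -2 - v^2 \ge -2$. As $m^2 \in 4\Z$, we get $m^2 \ge 0$. So $\omega_1 \in D'$, and $R_{\omega_1}$ is the root system of $D_4$.

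Let $X_1$ and $\sigma_1$ be given by Propositions \ref{prop32} (1) and \ref{prop41} (2) for $B = \{c, c_1, c_2, c_3\}$. The smooth rational curves of classes $c_1$, $c_2$, $c_3$ are mutually disjoint, and each meets $C$ at one point. These three curves and $C$ are all preserved by $\Gamma$ and by $\sigma_1$. So $\Gamma$ and $\sigma_1$ fix three distinct points of $C \simeq \P^1$. In particular, $\Gamma$ acts trivially on $C$.
\end{proof}

We now prove Theorem \ref{thm2}. Apply Proposition \ref{prop33} to $X_1$. We obtain the family $\{X_{\omega}\}_{\omega \in V}$ and the homomorphisms $r_{\omega}$, with $r_{\omega_1}$ trivial.

By the universality of the Kuranishi family, applied to its complex conjugate, $\sigma_1$ extends to an anti-holomorphic automorphism of the germ of the family. This automorphism covers the map $\omega \mapsto s_1(\overline{\omega})$. For $\omega \in D^{s_1}$ close to $\omega_1$, it therefore gives an anti-holomorphic automorphism of $X_{\omega}$ which induces $s_1$ and depends continuously on $\omega$. As in the proof of Proposition \ref{prop41} (2), it is an involution which commutes with $\Gamma$ and preserves $C_{\omega}$. Let $\tau_{\omega}$ be its restriction to $C_{\omega} = \P^1$.

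The involution $\tau_{\omega_1}$ has a fixed point, so we may choose the coordinate on $\P^1$ with $\tau_{\omega_1}(z) = \overline{z}$. The conjugacy class of this involution is open. Hence there are $g_{\omega} \in \PGL_2(\C)$, tending to $1$ as $\omega \to \omega_1$ in $D^{s_1}$, such that $g_{\omega} \tau_{\omega} g_{\omega}^{-1} = \tau_{\omega_1}$. It follows that
$$g_{\omega}\, r_{\omega}(\Gamma)\, g_{\omega}^{-1} \subset \PGL_2(\R)\,\, .$$

By Proposition \ref{prop41} (1), we can let $\omega$ tend to $\omega_1$ along a sequence in $D^{s_1} \cap (D'' \setminus Z)$. The homomorphisms $g_{\omega} r_{\omega} g_{\omega}^{-1}$ are then injective by Proposition \ref{prop34}, and they converge to the trivial homomorphism. As $\Gamma$ is finitely generated, all but finitely many of them take values in the identity component $\PSL_2(\R)$. This proves Theorem \ref{thm2}.

\section{Proof of Theorems \ref{thm1} and \ref{thm3}}\label{sect5}

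We first treat the compact real form.

\begin{proposition}\label{prop51}
There is $\omega \in D''$ such that $\rho_{\omega}$ is injective and its image is conjugate to a subgroup of $\PSU(2)$.
\end{proposition}

\begin{proof}
Put $H := U \oplus E_8$ and write $\Lambda = H \oplus H \oplus U$. Consider the involution
$$s_2(x, y, u) := (y, x, -u)\,\, .$$
Its invariant lattice is isomorphic to $H(2) = U(2) \oplus E_8(2)$, and its anti-invariant lattice to $H(2) \oplus U$.

By Theorem \ref{thm21} (1), the lattice $U \oplus P$ in (\ref{eq31}) has a primitive embedding in $H$. So $M$ has a primitive embedding in $H(2)$. Sending $c$ to a root of $U$, we get a primitive embedding of $N$ in the anti-invariant lattice of $s_2$. By Theorem \ref{thm21} (2), we may conjugate $s_2$ in ${\rm O}(\Lambda)$ so that this embedding is the given inclusion $N \subset \Lambda$. Then $s_2$ is admissible.

Choose $\omega \in D^{s_2} \cap (D'' \setminus Z)$ by Proposition \ref{prop41} (1). Then $\rho_{\omega}$ is injective. The involution $\sigma$ in Proposition \ref{prop41} (2) has no fixed point, by Theorem \ref{thm23}. So $\rho_{\omega}(\Gamma)$ centralizes a fixed point free anti-holomorphic involution of $C$, and this centralizer is conjugate to $\PSU(2)$.
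\end{proof}

\begin{proposition}\label{prop52}
The group $\Gamma$ embeds in every connected Lie group whose Lie algebra is $\mathfrak{sl}_2(\R)$ or $\mathfrak{su}(2)$.
\end{proposition}

\begin{proof}
Let $\tilde{G} \to G$ be a covering of connected Lie groups. Then the existence of a lift to $\tilde{G}$ is a locally constant property on $\Hom(\Gamma, G)$. Indeed, fix a finite presentation of $\Gamma$, and lift the images of the generators continuously near a given homomorphism. The relators take values in the discrete central kernel, so these values are locally constant. Whether they can all be made trivial by changing the lifts depends only on these values.

A connected Lie group with Lie algebra $\mathfrak{sl}_2(\R)$ is a covering of $\PSL_2(\R)$. The trivial homomorphism lifts to it. Hence so do almost all of the embeddings in Theorem \ref{thm2}, and a lift of an embedding is an embedding.

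For the same reason, $\rho_{\omega}$ lifts to $\SL_2(\C)$ when $\omega \in D''$ is close to $\omega_1$. As $D''$ is connected, Proposition \ref{prop33} shows that $\rho_{\omega}$ lifts for all $\omega \in D''$. Thus the embedding in $\PSU(2) \simeq \SO(3)$ given by Proposition \ref{prop51} lifts to $\SU(2)$. These two are the only connected Lie groups with Lie algebra $\mathfrak{su}(2)$.
\end{proof}

Let $G$ be a non-solvable connected Lie group. By the Levi decomposition, its Lie algebra has a non-zero semisimple subalgebra. So it has a subalgebra isomorphic to $\mathfrak{sl}_2(\R)$ or $\mathfrak{su}(2)$. By Proposition \ref{prop52}, the group $\Gamma$ embeds in the corresponding connected Lie subgroup of $G$. Conversely, $\Gamma$ contains a non-abelian free group, namely the level two congruence subgroup of $\PSL_2(\Z)$. So it embeds in no solvable group. The last assertion of Theorem \ref{thm1} follows from the commensurability recalled in the Introduction. This proves Theorem \ref{thm1}.

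We turn to Theorem \ref{thm3}. Let $\sY \subset \Hom(\Gamma, \PGL_2(\C))$ be the Zariski closure of the set of all conjugates of all $\rho_{\omega}$ with $\omega \in D''$.

\begin{proposition}\label{prop53}
The variety $\sY$ is irreducible and is defined over $\Q$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop33}, we can cover $D''$ by connected open subsets $V$ carrying holomorphic families $r_{\omega}$. Let $\sY_V$ be the Zariski closure of the image of the holomorphic map
$$\PGL_2(\C) \times V \to \Hom(\Gamma, \PGL_2(\C))\,\, ;\,\, (g, \omega) \mapsto g r_{\omega} g^{-1}\,\, .$$
By the identity theorem, $\sY_V$ is irreducible, and it does not change when $V$ is replaced by a non-empty open subset. As $D''$ is connected, all $\sY_V$ coincide. So $\sY$ is irreducible.

The points $\omega \in D''$ with $\Lambda \cap \omega^{\perp} = N$ are dense, so the conjugates of the corresponding $\rho_{\omega}$ are Zariski dense in $\sY$. Let $X$ be the adapted surface of such a period $\omega$, and let $\alpha$ be a field automorphism of $\C$. The conjugate surface $X^{\alpha}$ carries the curve $C^{\alpha}$ and an action of $\Gamma$. We have a $\Gamma$-equivariant identification $\NS(X^{\alpha}) = N$, under which $\sP$ consists of nef classes. This identification extends to a marking of $X^{\alpha}$ by Theorem \ref{thm21} (2).

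We may assume that the period $\omega'$ of $X^{\alpha}$ lies in $D$. Indeed, the isometry $-s_1$ is the identity on $N$ and sends the point $\omega_1$ to $\overline{\omega}_1$, so it interchanges $D$ and its complex conjugate. As $\NS(X^{\alpha}) = N$, the computation in the proof of Proposition \ref{prop31} gives $\omega' \in D''$. Hence $X^{\alpha}$ is adapted.

The action of $\Gamma$ on $X^{\alpha}$ preserves the holomorphic $2$-form, so it is trivial on the transcendental lattice $T$. It is therefore the action in Proposition \ref{prop32} (2). Thus $\alpha \circ \rho_{\omega}$ is conjugate to $\rho_{\omega'}$. We conclude that $\sY$ is stable under all automorphisms of $\C$, and so it is defined over $\Q$.
\end{proof}

By Proposition \ref{prop33} applied to $X_0$ and to $X_1$, the variety $\sY$ contains the inclusion $\Gamma \subset \PGL_2(\C)$ and the trivial homomorphism. Being defined over $\Q$, it contains the complex conjugate of the inclusion. By construction, it contains the embeddings found in Section \ref{sect4} and in Proposition \ref{prop51}. This shows Theorem \ref{thm3} (1).

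As $\sY$ is absolutely irreducible, the Lang--Weil estimate and Hensel's lemma show that, for all large $p$, it has a smooth point with values in $\PGL_2(\Z_p)$. A small neighborhood of this point in $\sY(\Q_p)$ is a $p$-adic manifold of dimension $\dim \sY$, and it consists of homomorphisms to $\PGL_2(\Z_p)$. For each $\gamma \ne 1$, the homomorphisms killing $\gamma$ form a proper closed subvariety of $\sY$, which meets this neighborhood in a nowhere dense set. By Baire's theorem, the neighborhood contains an embedding. This proves Theorem \ref{thm3}.

\begin{remark}\label{rem51}
Injectivity enters our argument only through the Kummer surface $X_0$, on which the action on the curve is linear. The family of representations can be constructed for other hyperbolic lattices $M$ without roots, including some whose orthogonal groups are cocompact or act on hyperbolic spaces of higher dimension. Coble's question corresponds to $M = U(2) \oplus E_8(2)$. In these cases no member of the family carries a linear action of the whole group, and we do not know whether the very general representation is faithful.
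\end{remark}

\end{document}
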